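\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\T{\mathbb T}
\def\J{\mathcal J}\def\eps{\varepsilon}
\newcommand{\normC}[2]{\lVert #1\rVert_{C^{#2}}}

\title{Spectral determination of generic potentials\\ in the Frenkel--Kontorova model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study whether the potential of a standard-like map can be recovered from Mather's $\beta$-function. We show that a generic smooth potential whose map has a smooth invariant circle is determined by $\beta$, up to translation and reflection, among all smooth potentials. No smallness, symmetry or closeness is assumed. In fact, it is enough to know the jumps of $\beta'$ at the rationals near the rotation number of the circle. The proof builds a deformed Fourier basis near a circle of periodic orbits, and solves a phase retrieval problem in it. On an open set of potentials without invariant circles, the conclusion fails.
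\end{abstract}

\section{Introduction and Main Results}

\subsection{Standard maps and the devil's staircase}

Let $\T=\R/\Z$ and let $V:\T\to\R$ be a potential. The equilibria of the Frenkel--Kontorova chain are the solutions of
\[
x_{i+1}-2x_i+x_{i-1}=V'(x_i).
\]
They correspond to the orbits of the twist map $F_V(x,y)=(x+y+V'(x),\,y+V'(x))$, whose generating function is
\[
H_V(x,x')=\tfrac12(x'-x)^2+V(x).
\]
Mather's function $\beta_V(\omega)$ is the least mean action of a configuration with mean spacing $\omega$. It is convex. The inverse of $\beta_V'$ gives the spacing of the ground state as a function of the applied tension, and is known as the \emph{devil's staircase} \cite{Aubry}. Its step at a rational $p/q$ has \emph{width}
\[
\ell_V(p/q)=\beta_V'(p/q+0)-\beta_V'(p/q-0).
\]

The potentials $V(\pm x+c)$ all have the same $\beta$-function. Fierobe and Tsodikovich \cite{FT} raise the problem of classifying the \emph{marked isospectral sets}
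\[
\mathscr I_\beta(V)=\{W\in C^\infty(\T)\mid \beta_W=\beta_V\}.
\]
They show that if $V$ is one of the integrable potentials of Suris \cite{Suris}, of small eccentricity, then the elements of $\mathscr I_\beta(V)$ close to $V$ are Suris potentials. Their argument rests on the vanishing of $\ell_V$ on an interval. Here we treat typical potentials, which are not integrable.

\subsection{Spectral rigidity}

Invariant circles are always assumed to be non-contractible. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a residual set $\mathcal R\subset C^\infty(\T)$ with the following property. Let $V\in\mathcal R$, and suppose that $F_V$ has a $C^\infty$ invariant circle with irrational rotation number $\omega$. If $W\in C^\infty(\T)$ satisfies
\[
\ell_W(p/q)=\ell_V(p/q)
\]
for all rationals $p/q$ in some neighborhood of $\omega$, then $W(x)=V(\pm x+c)+c'$ for some constants $c,c'$.
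\end{theorem}

The competitor $W$ is arbitrary. It need not be generic or close to $V$, and $F_W$ is not assumed to have any invariant circle. Some genericity of $V$ is necessary, since all Suris potentials of small eccentricity have $\ell_V=0$ on $[\frac16,\frac13]$, see \cite{FT}.

Let $\mathcal U\subset C^\infty(\T)$ be the set of potentials that have a smooth invariant circle with Diophantine rotation number. By KAM theory it is open \cite{Herman,Yoccoz}. It contains $0$, the Suris potentials considered in \cite{FT}, and potentials of arbitrarily large $C^2$ norm.

\begin{corollary}\label{cor:beta}
For every $V$ in a residual subset of $\mathcal U$,
\[
\mathscr I_\beta(V)=\{V(\pm x+c)\mid c\in\T\}.
\]
\end{corollary}

The closest earlier result that we know of is due to Helfter \cite{Helfter}. For analytic potentials near zero, he proves that $V\mapsto\beta_V$ is locally injective on typical \emph{finite-dimensional} affine families. He also rules out isospectral deformations with finite Fourier support for typical even potentials. Theorem \ref{thm:main} is global and places no restriction on $W-V$. The regularity and quasi-analyticity of $\beta$ are studied in \cite{CMSS,FKT}. For convex billiards, related work includes the deformational rigidity of symmetric nearly circular tables \cite{DKW}, the recovery of Lyapunov exponents \cite{HKS}, and the compactness of marked isospectral sets \cite{Vig}.

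Our use of a circle of periodic orbits to build a Fourier-type basis follows \cite{ADK,FT}. In those works the resonant coefficients vanish. Here they do not, and the widths reveal only their moduli. We therefore add to $V$ a faint oscillation of very high frequency, as Baire's theorem allows us to do. We show that the competitor has to carry a matching oscillation. The way its modulus is distributed among the resonances then reveals the underlying potential.

\subsection{Flexibility at strong coupling}

The hypothesis on invariant circles cannot simply be dropped. The next statement is an elementary consequence of the second variation argument behind Mather's non-existence criterion \cite{Mather84}.

\begin{theorem}\label{thm:flex}
Suppose that $\min V''<-2$. Then $\beta_{V+\varphi}=\beta_V$ for every $\varphi\ge0$ supported in $\{V''<-2\}$. In particular, $\mathscr I_\beta(V)$ is infinite-dimensional.
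\end{theorem}

We do not decide what happens between these two regimes. Our method also says nothing about an individual analytic potential.

\medskip
\noindent\textbf{Structure of the paper:} Section \ref{sec:bg} collects the facts on twist maps that we need. Section \ref{sec:action} computes the width of a weak resonance. Section \ref{sec:aa} constructs approximate action-angle coordinates near a periodic circle, and Section \ref{sec:basis} studies the associated Fourier basis. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Corollary \ref{cor:beta} and Theorem \ref{thm:flex} are proved in Section \ref{sec:rest}.

\section{Twist maps and periodic circles}\label{sec:bg}

Adding a constant to $V$ does not change $\ell_V$, so until Section \ref{sec:rest} all potentials have zero mean. We write $e(x)=e^{2\pi ix}$. Given a rotation number $\omega$, we put $f^\pm(\theta)=f(\theta\pm\omega)$ and $\nabla f=f^+-f$.

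A \emph{hull function} of $V$ at $\omega$ is a lift $U$ of an orientation-preserving circle diffeomorphism such that
\[
U^+-2U+U^-=V'\circ U .
\]
Since $\int_0^1U'(U^+-2U+U^-)=0$, every such lift $U$ is a hull function at $\omega$ of exactly one potential. We denote that potential by $V_{U,\omega}$.

We use the following standard facts \cite{Bangert,Mather90,Siburg}. For all integers $p$ and $q\ge1$, the least action of a configuration with $x_{i+q}=x_i+p$ is $q\beta_V(p/q)$, and the minimizers are cyclically ordered. Fix $p/q$ in lowest terms and put
\[
h_V(x,x')=\min\Big\{\sum_{i=0}^{q-1}H_V(x_i,x_{i+1})\ \Big|\ x_0=x,\ x_q=x'+p\Big\}-q\beta_V(p/q).
\]
This function is continuous in $(V,x,x')\in C^0\times\R^2$. It satisfies $\min_xh_V(x,x)=0$ and
\begin{equation}\label{eq:twist}
h_V(x,x')+h_V(y,y')>h_V(x,y')+h_V(y,x')\qquad(x<y,\ y'<x').
\end{equation}
The three conditions below are equivalent:
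\begin{itemize}
\item $\ell_V(p/q)=0$;
\item $h_V(x,x)=0$ for all $x$;
\item $F_V$ has an invariant Lipschitz graph consisting of periodic points of rotation number $p/q$.
\end{itemize}
When they hold, we say that $V$ has a \emph{periodic circle} at $p/q$.

The \emph{cost} of a chain $x_0,\dots,x_n$ is $\sum h_V(x_i,x_{i+1})$. By \eqref{eq:twist} and rearrangement, a closed chain costs at least $\sum_{i<n}h_V(x_i,x_i)$. The least cost of a chain with $n$ steps and $x_n=x_0\pm1$ is $nq\big(\beta_V(\frac pq\pm\frac1{nq})-\beta_V(\frac pq)\big)$, and it is attained by a monotone chain. By convexity of $\beta_V$,
\begin{equation}\label{eq:chains}
\ell_V(p/q)=A^++A^-,
\end{equation}
where $A^\pm$ is the infimum of the costs of monotone chains with $x_n=x_0\pm1$. In particular, $\ell_V(p/q)$ is upper semicontinuous in $V$.

\begin{definition}
Let $I$ be an open interval. We call $(V,W)$ an \emph{$I$-pair} if it is the $C^1$ limit of pairs $(V_i,W_i)$ with $\ell_{V_i}=\ell_{W_i}$ on $I\cap\Q$.
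\end{definition}

The next lemma is a limiting form of the argument of \cite{Mather90}. It is what gives us control on an arbitrary competitor.

\begin{lemma}\label{lem:transfer}
If $(V,W)$ is an $I$-pair and $V$ has a periodic circle at $p/q\in I$, then so does $W$.
\end{lemma}

\begin{proof}
By semicontinuity, $\ell_{W_i}(p/q)\to0$. Write $h=h_{W_i}$. Choose an increasing and a decreasing chain as in \eqref{eq:chains}, with total cost tending to $0$, and extend them periodically. Fix $x_*\in\R$. The first chain has a step $(x,x')$ with $x\le x_*<x'$, and the second has a step $(y,y')$ with $y'\le x_*<y$.

Follow the first chain from $x'$ to $x+1$, jump to $y'+1$, follow the second chain to $y$, and jump to $x'$. This closed chain costs the original total minus
\[
b=h(x,x')+h(y,y')-h(x,y')-h(y,x')\ge0 .
\]
It also costs at least $\max(h(x,x),h(x',x'))\geq0$. Hence $b$, $h(x,x)$ and $h(x',x')$ tend to $0$. Pass to a subsequence along which the four points converge. By \eqref{eq:twist} for $W$, in the limit $x=y=x_*$ or $x'=y'=x_*$. In both cases $h_W(x_*,x_*)=0$.
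\end{proof}

Periodic circles are known to be regular, see \cite{AMS}. We need uniform bounds.

\begin{lemma}\label{lem:hull}
Let $s\geq3$ and $\normC Ws\le M$, and suppose that $W$ has a periodic circle at $p/q$. Then $W$ has a hull function $U$ at $p/q$ such that $\normC{U'}{s-2}$ and $1/U'$ are bounded in terms of $s,M,q$.
\end{lemma}

\begin{proof}
The lift $f$ of the dynamics on the circle satisfies $f+f^{-1}=2x+W'$, so $C^{-1}\le f'\le C$ almost everywhere. The numbers $\xi_i=(f^i)'(x)$ form a positive Jacobi field. Therefore the iterates $(x_i,y_i)=F_W^i(x_0,y_0)$ satisfy
\[
\frac{\partial x_q}{\partial y_0}=\xi_0\xi_q\sum_{i=0}^{q-1}\frac1{\xi_i\xi_{i+1}}\ge c>0
\]
almost everywhere on the circle. By continuity, the lower bound holds everywhere on it. The implicit function theorem, applied to $x_q=x_0+p$, bounds $f$ in $C^{s-1}$. Now take $U^{-1}=\frac1q\sum_{i=0}^{q-1}(f^i-ip/q)$.
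\end{proof}

\section{Action estimates}\label{sec:action}

For a continuous function $P:\T\to\R$, put
\[
\J(P)=\int_0^1\sqrt{P-\min P}\;d\theta .
\]
Note that $|\J(P_1)-\J(P_2)|\le\sqrt{2\normC{P_1-P_2}0}$. Part (1) of the next lemma is the action estimate of \cite{ADK,FT}. Part (2) is a rigorous form of the pendulum approximation of a resonance \cite{Chirikov}.

\begin{lemma}\label{lem:width}
Let $\omega=p/q$ be in lowest terms, and let $C_0^{-1}\le U'\le C_0$ and $|U''|\le C_0$. Let $W=V_{U,\omega}+w$ with $\normC w1\le\epsilon\le q^{-7}$. Put
\[
P(\theta)=\frac1q\sum_{i=0}^{q-1}w(U(\theta+i/q)),\qquad \frac1\mu=\int_0^1\frac{d\theta}{U'U'^+}.
\]
The following hold, with constants depending only on $C_0$.
\begin{enumerate}
\item If $W$ has a periodic circle at $p/q$, then $P-\min P=O(q^2\epsilon^2)$.
\item If $q$ is large, then $\ell_W(p/q)=\big(2\sqrt{2\mu}+O(1/q)\big)\J(P)+O(\epsilon^{2/3})$.
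\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y'=U'(U-U^-)$ and $d=\theta'-\theta-\omega$. Differentiating first in $\theta'$, and then along $d=0$, one checks that
\begin{gather*}
H_W(U(\theta),U(\theta'))=\mathrm{const}+Y(\theta')-Y(\theta)+R(\theta,d)+w(U(\theta)),\\
R(\theta,d)=\int_0^dU'(\theta+\omega+u)\,\big(U(\theta+u)-U(\theta)\big)\,du .
\end{gather*}
The terms with $Y$ do not affect $h_W(x,x)$, and they contribute opposite amounts to $A^+$ and $A^-$. We drop them, and denote by $h(\theta,\theta')$ the function that replaces $h_W$.

Consider a segment $\theta_0=\theta,\dots,\theta_q=\theta+D+p$. Put $d_i=\theta_{i+1}-\theta_i-\omega$ and $\delta=\sum|d_i|$. Then
\begin{gather*}
\sum w(U(\theta_i))=qP(\theta)+O(q\epsilon\delta),\qquad \sum R(\theta_i,d_i)\ge c\delta^2/q,\\
\sum R(\theta_i,d_i)=\tfrac12\sum (U'U'^+)(\theta+i\omega)\,d_i^2+O(\delta^3).
\end{gather*}
Comparison with the segment $d_i=D/q$ shows that a minimizing segment has $\delta\le C(|D|+q^2\epsilon)$. Put $\bar P=P-\min P$ and
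\[
\Sigma(\theta)=\sum_{i=0}^{q-1}\frac1{(U'U'^+)(\theta+i\omega)}=\frac q\mu+O(1).
\]
Minimizing the quadratic form under the constraint $\sum d_i=D$, and using $\min_\theta h(\theta,\theta)=0$, we get
\begin{equation}\label{eq:hexp}
h(\theta,\theta+D)=\frac{D^2}{2\Sigma(\theta)}+q\bar P(\theta)+O\big(|D|^3+q\epsilon|D|+q^3\epsilon^2\big).
\end{equation}
The case $D=0$ proves (1).

For (2), let $f=\sqrt{2q\bar P/\Sigma}$. Then $f=O(\sqrt\epsilon)$, and $f$ varies by $O(\epsilon^{2/3})$ on any interval of length $\epsilon^{1/3}$. By \eqref{eq:chains}, it suffices to show that $A^\pm=\int_0^1f+O(\epsilon^{2/3})$.

\emph{Upper bound.} Go around the circle with steps of length $|D|=\sqrt{2q\Sigma(\bar P+\epsilon^{4/3})}$. These lengths lie between $cq\epsilon^{2/3}$ and $\epsilon^{1/3}$. By \eqref{eq:hexp}, each step costs $|D|(f(\theta)+O(\epsilon^{2/3}))$. The last, shortened step costs $O(q\epsilon)$.

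\emph{Lower bound.} Moving the last point of a minimizing segment gives
\[
h(\theta,\theta+D)\ge h(\theta,\theta)-C(|D|+q^2\epsilon)|D| .
\]
We use this, together with $h(\theta,\theta)\ge0$ and the case $D=0$ of \eqref{eq:hexp}, when $|D|\le q^2\epsilon$. Otherwise we use \eqref{eq:hexp} directly. In both cases
\[
h(\theta,\theta+D)\ge\frac{D^2}{2\Sigma}+\big(q\bar P-Cq^3\epsilon^2\big)_+-C|D|(D^2+q^2\epsilon).
\]
For $|D|\le\epsilon^{1/3}$, the inequality of arithmetic and geometric means bounds this below by $|D|(f(\theta)-C\epsilon^{2/3})$. For $|D|\ge\epsilon^{1/3}$, we have instead $h\ge cD^2/q\ge|D|\max f$. Summing along a monotone chain finishes the proof.
\end{proof}

\section{Action-angle coordinates near a periodic circle}\label{sec:aa}

From now on $\omega_0=p_0/q_0$ is in lowest terms, with $q_0\ge3$ odd. Unless stated otherwise, $f^\pm$ and $\nabla$ refer to $\omega_0$. We write
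\[
\langle f\rangle(\theta)=\frac1{q_0}\sum_{i=0}^{q_0-1}f(\theta+i/q_0).
\]
The equation $\nabla f=g$ is solvable if and only if $\langle g\rangle=0$. The solution with $\langle f\rangle=0$ is then a fixed linear combination of translates of $g$.

A hull function $U_0$ at $\omega_0$ is \emph{normalized} if $\langle1/(U_0'U_0'^+)\rangle$ is a constant, which we denote by $1/\mu$. We then put $\gamma=\mu/(U_0'U_0'^+)$, so that $\langle\gamma\rangle=1$. Any hull function $U$ can be normalized without changing the potential. Indeed, take $U_0=U\circ\psi$, where $(\psi^{-1})'$ is proportional to $\langle1/(U'U'^+)\rangle^{-1/2}$.

\subsection{Splitting the potential}

Fix an integer $s\ge s_0:=10^4$ and a constant $K$. Let $Q$ be a large parameter. All other constants may depend on $s,K,\omega_0$ and on the stated bounds, but not on $Q$. Put
\[
N=Q^{1-1/s},\qquad \Lambda_a=1+N^{a+3-s}.
\]
A function $f$ has \emph{weight} $i$ if $\normC fa\le C_a\Lambda_{a+i}$ for all $a\ge0$. Weights add under multiplication, and differentiation raises the weight by one. We also note that
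\begin{equation}\label{eq:Lambda}
\Lambda_a\Lambda_b\le4\Lambda_{a+b-1}\qquad(a,b\ge1).
\end{equation}

\begin{definition}
A \emph{splitting} of $W$, of order $s$ at scale $Q$, is a decomposition $W=V_{U_0,\omega_0}+w$ in which $U_0$ is normalized, $U_0'$ is bounded below and has weight $0$, and
\[
\normC w1\le CQ^{2-s},\qquad \normC w{s-2}\le C .
\]
\end{definition}

Suppose that $W$ is bounded in $C^{s'}$, with $s'\ge s$, and has a periodic circle at $\omega_0$. Then it has a splitting with
\begin{equation}\label{eq:split}
\normC w1\le CN^{1-s'}.
\end{equation}
To see this, take the hull function $U$ of Lemma \ref{lem:hull} and apply a smooth Fourier cutoff at frequency $N$ to its periodic part. This changes $U$, and hence $W'=(U^+-2U+U^-)\circ U^{-1}$, by $O(N^{1-s'})$ in $C^0$. Then normalize. The weight is preserved, by the usual tame estimates for compositions and inverses.

\subsection{Nearby rotation numbers}

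The next lemma is an analogue of the expansion of a billiard near its boundary \cite{MM}. Equation \eqref{eq:evol} below is a form of the factorization of the linearized equation used in \cite{LM}.

\begin{lemma}\label{lem:aa}
Let $U_0$ be as in a splitting. There are a function $\eta$, depending only on $U_0$, and lifts of circle diffeomorphisms $U_t$, $|t|\le K/Q$, such that:
\begin{enumerate}
\item $1+\nabla\eta=\gamma$ and $\normC\eta{s-3}\le C$;
\item $\normC{U_t'}{s-3}\le C$, and $U_t=U_0+tU_0'\eta+O(t^2)$ in $C^{300}$;
\item $\normC{V_{U_t,\omega_0+t}-V_{U_0,\omega_0}}1\le CQ^{-2s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We look for formal series $U=U_0+\sum_{i\geq1} t^iu_i$, $\xi=\sum t^i\eta_i$ and $\mu(t)=\mu+\sum_{i\ge1}t^i\mu_i$ that satisfy
\begin{equation}\label{eq:evol}
\partial_tU=U'\xi,\qquad 1+\xi^+-\xi=\frac{\mu(t)}{U'U'^+},
\end{equation}
where the shifts are by $\omega_0+t$. Let $\mathcal E=U^+-2U+U^--V_{U_0,\omega_0}'(U)$, with the same shifts. Then \eqref{eq:evol} gives
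\[
\partial_t\mathcal E-\xi\mathcal E'=U'^+(1+\xi^+-\xi)-U'^-(1+\xi-\xi^-)=0 .
\]
Since $\mathcal E=0$ at $t=0$, the formal series $\mathcal E$ vanishes.

At order $0$, equation \eqref{eq:evol} reads $1+\nabla\eta_0=\gamma$. This determines $\eta_0-\langle\eta_0\rangle$. Suppose that $\eta_0,\dots,\eta_{i-2}$ and $\eta_{i-1}-\langle\eta_{i-1}\rangle$ are known, and put $y=\langle\eta_{i-1}\rangle$. The function $y$ contributes $U_0'y/i$ to $u_i$. Hence the equation at order $i$ is
\[
\nabla\eta_i+y'=-\tfrac1i(2\gamma y'-\gamma'y)+\gamma\mu_i/\mu+E_i ,
\]
where $E_i$ is already known. Since $\langle\gamma\rangle=1$, it is solvable exactly when
\begin{equation}\label{eq:solv}
(1+2/i)\,y'=\mu_i/\mu+\langle E_i\rangle .
\end{equation}
This determines $\mu_i$, then $y$ (with zero mean), and then $\eta_i-\langle\eta_i\rangle$.

We claim that $u_i'$ has weight $i$ and $\eta_i'$ has weight $i+1$. The proof is an induction along the construction, with $u_0=U_0$. We have
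\[
iu_i'=\sum_{a+b=i-1}(u_a'\eta_b'+u_a''\eta_b).
\]
The factors $\eta_b$ have zero mean, so they are $O(\Lambda_{b+1})$. By \eqref{eq:Lambda}, every term of the sum has weight $i$ once the claim is known for its factors. The same holds for the part of $u_i'$ that does not involve $y$. Expanding the shifts in powers of $t$ then shows that $E_i$ has weight $i$. Hence so do $\mu_i$, $y'$, $u_i'$ and $\nabla\eta_i$, which proves the claim.

Put $\eta=\eta_0$, and let $U_t$ be the truncation of $U$ at order $2s^2$. Since $N|t|\le KQ^{-1/s}$, the weights give (1) and (2). They also show that the partial derivatives of $U_t(\theta)$ of total order $b\ge1$ are $O(N^{b-1})$. Moreover $\normC{V'_{U_0,\omega_0}}b=O(N^b)$. By Taylor's formula in $t$, the value of $\mathcal E$ on $U_t$ is $O((N|t|)^{2s^2})=O(Q^{-2s})$. This is (3).
\end{proof}

\subsection{Choice of the base potential}

\begin{lemma}\label{lem:base}
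Suppose that $F_V$ has a smooth invariant circle with irrational rotation number in the open interval $I$. Then every $C^\infty$ neighborhood of $V$ contains a potential $V_{U_0,\omega_0}$ such that:
\begin{enumerate}
\item $\omega_0\in I$, $q_0\geq3$ is odd, and $U_0$ is normalized;
\item the function $\eta$ of Lemma \ref{lem:aa} is real analytic;
\item $\eta'$ attains its maximum only at $0$, and is not even.
\end{enumerate}
In particular, the $2q_0$ functions $\eta'(\pm\theta+i/q_0)$ are pairwise distinct.
\end{lemma}

\begin{proof}
The dynamics $f$ on the circle satisfies $f+f^{-1}=2x+V'$. For suitable arbitrarily small $a$, the map $f+a$ has a Diophantine rotation number $\omega_*\in I$. It is then smoothly conjugate to a rotation, by the theorem of Herman and Yoccoz \cite{Yoccoz}. So we may assume that $V=V_{U,\omega_*}$.

With shifts by $\omega_*$, solve $1+\nabla\eta_*=\mu/(U'U'^+)$, where $\eta_*$ has zero mean. Conversely, $\eta_*$ determines $U$ up to an additive constant, through
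\begin{equation}\label{eq:recover}
\log U'+\log U'^+=\mathrm{const}-\log(1+\nabla\eta_*),\qquad \int_0^1U'=1.
\end{equation}
This dependence is continuous in $C^\infty$, because $|1+e(l\omega_*)|$ has a polynomial lower bound. So we may assume that $\eta_*$ is a trigonometric polynomial. We may also assume that $\eta_*'$ has a unique maximum, at which its second and third derivatives are nonzero.

Let $q_0$ be a large prime and $|\omega_0-\omega_*|\le1/q_0$. Define $U_0$ by \eqref{eq:recover} with shifts by $\omega_0$. Then $U_0$ is analytic and normalized. The numbers $|1+e(l\omega_0)|$ have a polynomial lower bound in $l$ that is uniform in $q_0$. For $|l|$ below a small power of $q_0$ this is inherited from $\omega_*$, and for all $l$ they are at least $1/q_0$. Hence $U_0\to U$ and $V_{U_0,\omega_0}\to V$ in $C^\infty$ as $q_0\to\infty$.

By \eqref{eq:solv}, we have $\eta=\eta_*+y$ with $3y'=\langle E_1\rangle-\int E_1$. The function $E_1$ is analytic, and is bounded in $C^\infty$ uniformly in $q_0$. So $y$ is analytic and tends to $0$ in $C^\infty$. For large $q_0$, property (3) holds after a translation of $\theta$.
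\end{proof}

\section{A deformed Fourier basis}\label{sec:basis}

Fix integers $p_1,q_1$ with $p_1q_0-p_0q_1=1$. To $(n,j)\in\Z^2$ we associate
\[
p=np_0+jp_1,\qquad q=nq_0+jq_1,\qquad t=\frac pq-\omega_0=\frac j{qq_0}.
\]
Note that $\gcd(p,q)=\gcd(n,j)$. We call $(n,j)$ \emph{admissible} if $q\ge Q/K$ and $|t|\le K/Q$. In each application below, $K$ is taken large enough for the pairs involved to be admissible.

Given a splitting $W=V_{U_0,\omega_0}+w$, we put $g=w\circ U_0$ and
\[
c(n,j)=\int_0^1w(U_t(\theta))\,e(-q\theta)\,d\theta .
\]
Superscripts $V$ and $W$ will indicate the potential. The size of our error terms will be
\[
\rho=Q^{-s-50}.
\]
Since $w\circ U_t$ is bounded in $C^{s-2}$, we have $|c(n,j)|\le Cq^{2-s}$. So the coefficients $c(\nu n,\nu j)$ with $\nu q\ge Q^{1.01}$ add up to $O(\rho)$, and can always be ignored. If $W$ has a periodic circle at $\omega_0$, then Lemma \ref{lem:width}(1) gives
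\begin{equation}\label{eq:row0}
c(n,0)=O(\rho).
\end{equation}

\subsection{What the widths determine}

For a coprime admissible pair $(n,j)$, put
\[
P_{n,j}(\theta)=2\,\mathrm{Re}\sum_{\nu\ge1}c(\nu n,\nu j)\,e(\nu\theta).
\]

\begin{proposition}\label{prop:compare}
Let $(V,W)$ be an $I$-pair with $\omega_0\in I$, and suppose that both potentials are split. Let $(n,j)$ be coprime and admissible, with $q\le Q^{1.01}$. Then
\begin{equation}\label{eq:compare}
\J(P^W_{n,j})=\Big(\sqrt{\mu^V/\mu^W}+O(1/Q)\Big)\J(P^V_{n,j})+O(\sqrt\rho).
\end{equation}
If $D\geq1$ and $\sum_{\nu>D}|c^W(\nu n,\nu j)|\le\rho'$, then for every $\nu\ge1$
\begin{equation}\label{eq:bernstein}
|c^W(\nu n,\nu j)|\le CD^2\big(\normC{P^V_{n,j}}0+\rho+\rho'\big).
\end{equation}
One can always take $D=CQ^{0.01}$ and $\rho'=C\rho$.
\end{proposition}

\begin{proof}
Let $(V_i,W_i)\to(V,W)$ be pairs with equal widths. Apply Lemma \ref{lem:width}(2) to $V_i$ and to $W_i$, using the hull functions $U_t$ of the two splittings and $\epsilon=CQ^{2-s}$. By Lemma \ref{lem:aa}(3), the function $P$ of that lemma equals $P_{n,j}(q\theta)$ plus a constant, up to $O(Q^{-2s})$ and a term that tends to $0$ as $i\to\infty$. Since $\epsilon^{2/3}=O(\sqrt\rho)$, we obtain \eqref{eq:compare}.

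Let $P$ be a real trigonometric polynomial of degree at most $D$. By Bernstein's inequality, $P-\min P\ge\frac12(\max P-\min P)$ on an interval of length $c/D$. Thus $\max P-\min P\le CD^2\J(P)^2$. Applying this to the truncation of $P^W_{n,j}$, and using \eqref{eq:compare}, gives \eqref{eq:bernstein}.
\end{proof}

\subsection{Completeness}

Put $z=e(\eta/q_0-q_1\theta)$. Since $-q_1p_0\equiv1\pmod{q_0}$, we have $z^+/z=e(\gamma/q_0)$. As $\gamma>0$ and $\langle\gamma\rangle=1$, the points $z(\theta+i\omega_0)$, $0\le i<q_0$, go exactly once around the unit circle. In particular, they are uniformly separated.

For a function $g$ on $\T$, define $G_j[g]$ by $G_j[g](q_0\theta)=\langle gz^j\rangle(\theta)$. Then
\[
\widehat{G_j[g]}(n)=\int_0^1g\,z^je(-nq_0\theta)\,d\theta .
\]
Let $\mathcal S=\{2-q_0,\dots,0,1\}$, a set of $q_0$ consecutive integers. Inverting a Vandermonde matrix gives
\begin{equation}\label{eq:vander}
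g(\theta)=\sum_{j\in\mathcal S}\kappa_j(\theta)\,G_j[g](q_0\theta),
\end{equation}
where the functions $\kappa_j$ are bounded in $C^{200}$. The function
\[
\kappa:=\kappa_1=\frac{q_0\,z(\theta)^{q_0-2}}{\prod_{i=1}^{q_0-1}\big(z(\theta)-z(\theta+i/q_0)\big)}
\]
vanishes nowhere. The functions $B_j:=G_j[\kappa]$ satisfy
\begin{equation}\label{eq:B}
B_1=1,\qquad B_j=0\quad(2-q_0\le j\le0).
\end{equation}

We now relate $G_j[g]$ to $c(n,j)$. Let $\phi_t=U_t^{-1}\circ U_0=\theta-t\eta+O(t^2)$. Then $c(n,j)=\int g\,e(-q\phi_t)\phi_t'\,d\theta$. By Lemma \ref{lem:aa}(2),
\begin{align}
e(-q\phi_t)\phi_t'&=e(-q\theta)\,X,& \normC Xa&\le CQ^{a/100}\quad(a\le200,\ q\le Q^{1.01}),\label{eq:X}\\
e(-q\phi_t)\phi_t'&=e(-nq_0\theta)\,z^j(1+\chi),& \normC\chi{200}&\le C/Q\quad(j\text{ bounded}).\label{eq:chi}
\end{align}
For each of the multipliers $X$, $z^j$, $z^j\chi$ and $\kappa_j$, the Fourier coefficients beyond frequency $\sqrt Q$ add up to $O(Q^{-90})$. Against $g=O(Q^{2-s})$, these tails contribute $O(\rho)$. Put
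\[
\mathsf M(R)=\sup_{|l|\ge q_0R}|\hat g(l)| .
\]

\begin{lemma}\label{lem:complete}
Fix $0<\alpha<\alpha'$. Then:
\begin{enumerate}
\item $\mathsf M(\alpha'Q)\le C\sup\{|c(n,j)|:\ n\ge\alpha Q,\ j\in\mathcal S\}+C\rho$;
\item $|c(n,j)|\le CQ^{0.01}\mathsf M(\alpha Q)+C\rho$ for all admissible $(n,j)$ with $n\ge\alpha'Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) follows from \eqref{eq:X}, since $\sum|\hat X|\le C\normC X1$. For part (1), let $R\ge\alpha Q$. By \eqref{eq:vander} and \eqref{eq:chi},
\begin{gather*}
\mathsf M(R+2\sqrt Q)\le C\sup\big\{|\widehat{G_j[g]}(n)|:\ n\ge R+\sqrt Q,\ j\in\mathcal S\big\}+C\rho,\\
|\widehat{G_j[g]}(n)-c(n,j)|\le CQ^{-1}\mathsf M(n-\sqrt Q)+C\rho .
\end{gather*}
Combine the two estimates and iterate $52$ times, starting from $\mathsf M\le CQ^{2-s}$.
\end{proof}

As a first application, the competitor inherits the regularity of $V$.

\begin{proposition}\label{prop:reg}
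Let $(V,W)$ be an $I$-pair, and suppose that $V$ has a periodic circle at $\omega_0\in I$. If $\normC V{s+7}\le M$ and $\normC W{s_0}\le M$, then $\normC Ws\le C(s,M,\omega_0,I)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:transfer}, $W$ also has a periodic circle at $\omega_0$. By induction, it suffices to show the following: if $W$ is bounded in $C^s$ and $V$ in $C^{s+8}$, then $W$ is bounded in $C^{s+1}$.

Split both potentials at scale $Q$. By \eqref{eq:split}, $\normC{w^V}0\le CQ^{-s-5}$, so every $P^V_{n,j}$ is $O(Q^{-s-5})$. Each pair $(n,j)$ with $0\ne j\in\mathcal S$ is a multiple, by a factor less than $q_0$, of a coprime pair. Thus \eqref{eq:bernstein}, \eqref{eq:row0} and Lemma \ref{lem:complete}(1) give, for every fixed $\alpha>0$,
\[
\mathsf M^W(\alpha Q)\le CQ^{-s-4.9}.
\]
Let $U_0$ be the hull function in the splitting of $W$, and choose $\alpha q_0<\frac12\min U_0'$. For $Q\le l\le2Q$,
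\[
\hat W(l)=\hat V_{U_0,\omega_0}(l)+\int_0^1g^W\,e(-lU_0)\,U_0'\,d\theta .
\]
Each integration by parts gains a factor $N/Q=Q^{-1/s}$. Hence the first term is $O(Q^{-\infty})$, and so are the Fourier coefficients of $e(-lU_0)U_0'$ at frequencies below $\alpha q_0Q$. The remaining coefficients of this function add up to $O(Q)$. Therefore $|\hat W(l)|\le Cl^{-s-3.9}$, which bounds $W$ in $C^{s+1}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Put $d(V,W)=\min_{\pm,c}\normC{W-V(\pm\cdot+c)}0$. Let $I$ be an open interval with rational endpoints, and let $M$ be a positive integer. Define $\mathcal B_{I,M}$ as the set of smooth potentials $V$ such that:
\begin{itemize}
\item $F_V$ has a smooth invariant circle with irrational rotation number in $I$;
\item there is $W$ with $\normC W{s_0+1}\le M$, $\ell_W=\ell_V$ on $I\cap\Q$, and $d(V,W)\ge1/M$.
\end{itemize}
Every counterexample to the conclusion of the theorem lies in one of these countably many sets. So it suffices to show that each of them is nowhere dense.

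Suppose that the closure of $\mathcal B_{I,M}$ contains a nonempty open set $\mathcal O$. By the Arzel\`a--Ascoli theorem, every $V\in\mathcal O$ belongs to an $I$-pair $(V,W)$ with
\begin{equation}\label{eq:far}
\normC W{s_0}\le M,\qquad d(V,W)\ge1/M .
\end{equation}
Choose $V_0=V_{U_0,\omega_0}\in\mathcal O$ as in Lemma \ref{lem:base}. In this section, $U_0,\mu,\eta,z,\kappa$ and $B_j$ refer to $V_0$. Fix $s\ge s_0$ so large that:
\begin{itemize}
\item $\mathcal O$ contains all smooth potentials sufficiently $C^s$-close to $V_0$;
\item at every point, the $2q_0$ functions $\eta'(\pm\theta+i/q_0)$ have pairwise distinct $(s-5)$-jets.
\end{itemize}
The second condition can be met because these functions are analytic and distinct.

\subsection{The test potentials}

Let $Q=k$ be a large integer, and put $\eps=k^{-s-8}$, so that $\rho=k^{-42}\eps$. Put
\[
A_0=1,\qquad A_m(\vartheta)=1+e(m\vartheta)\quad(m\ge1),\qquad n_m=k+m\lfloor\sqrt k\rfloor .
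\]
Define $v$ by
\[
v(U_0(\theta))=2\eps\,\mathrm{Re}\sum_{0\le m\le\log k}A_m(q_0\theta)\,e(n_mq_0\theta)\,\kappa(\theta).
\]

We correct $V_0+v$ so that the periodic circle survives. Since $B_0=0$, we have $\langle v\circ U_0\rangle=0$. Hence the equation
\[
U_0'U_0'^+(\xi^+-\xi)-U_0'U_0'^-(\xi-\xi^-)=(v\circ U_0)'
\]
can be solved on each finite orbit, with $\normC\xi a\le C_a\eps k^{a+1}\log k$. Up to the factor $U_0'$, this is the linearization of the hull equation in the direction $U_0'\xi$. Therefore the potential $V_k:=V_{U_0+U_0'\xi,\,\omega_0}$ satisfies
\[
V_k=V_0+v+\mathrm{const}+O(\eps^2k^{a+5})\quad\text{in }C^a,\text{ for every }a.
\]
It has a periodic circle at $\omega_0$, and it tends to $V_0$ in $C^{s+7}$. In particular $V_k\in\mathcal O$ for large $k$.

We split $V_k$ as $V_0+(V_k-V_0)$. By \eqref{eq:X}, for admissible pairs,
\begin{equation}\label{eq:Vout}
c^V(n,j)=O(\rho)\qquad\text{if }|n-k|\ge k^{2/3}.
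\end{equation}
By \eqref{eq:chi}, for bounded $j$,
\begin{equation}\label{eq:Vin}
c^V(n,j)=\eps\sum_{0\le m\le\log k}\widehat{A_mB_j}(n-n_m)+O(\eps/k)=O(\eps).
\end{equation}

Let $W_k$ be a competitor for $V_k$ as in \eqref{eq:far}. By Lemma \ref{lem:transfer} and Proposition \ref{prop:reg}, it has a periodic circle at $\omega_0$, and it is bounded in $C^s$ uniformly in $k$. So it has a splitting of order $s$ at scale $k$.

\subsection{The competitor has no higher harmonics}

A width does not tell us which harmonic of $P_{n,j}$ produced it. The factor $\kappa$ in the definition of $v$ was chosen to remove this ambiguity.

Let $n\ge1.2k$ and $0\ne j\in\mathcal S$. Write $(n,j)=b\,(n',j')$ with $(n',j')$ coprime and $b\geq1$. Suppose that a multiple $(\nu n',\nu j')$ satisfies $|\nu n'-k|<k^{2/3}$. Then $\nu<b$. In particular $b\ge2$, so $j\neq1$, and therefore $j<\nu j'<0$. By \eqref{eq:B} and \eqref{eq:Vin}, the coefficient $c^V(\nu n',\nu j')$ is $O(\eps/k)$. Together with \eqref{eq:Vout}, this gives $P^V_{n',j'}=O(\eps/k)$.

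Now \eqref{eq:bernstein} yields $c^W(n,j)=O(\eps k^{-0.98})$. By \eqref{eq:row0}, the same bound holds for $j=0$. Applying both parts of Lemma \ref{lem:complete}, we find that for every coprime admissible pair $(n,j)$,
\begin{equation}\label{eq:nohigh}
\sum_{\nu:\ \nu n\ge1.4k}|c^W(\nu n,\nu j)|=O(\eps k^{-0.96}).
\end{equation}
We may therefore use \eqref{eq:bernstein} with a bounded $D$ and with $\rho'=O(\eps k^{-0.96})$. This gives $c^W(n,j)=O(\eps)$ for $n\ge k/2$ and $j\in\mathcal S$. By Lemma \ref{lem:complete}(1),
\begin{equation}\label{eq:bounded}
\mathsf M^W(0.6k)=O(\eps).
\end{equation}

\subsection{Passing to the limit}

By a diagonal argument, we pass to a subsequence of $k$ with the following properties.
\begin{itemize}
\item The hull functions in the splittings of $W_k$, taken modulo integers, converge in $C^{s-4}$ to some $\tilde U$. The corresponding functions $\eta^W$ converge in $C^{s-4}$ to some $\tilde\eta$.
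\item For all $m$ and $j\geq1$, the residue of $n_m$ modulo $j$ is eventually constant.
\item For all $m$ and $l$, the numbers $\eps^{-1}\hat g^W(q_0n_m+l)$ converge. By \eqref{eq:bounded} their limits are bounded in $l$, so they are the Fourier coefficients of a distribution $T_m$.
\end{itemize}
Then $W_k\to V_{\tilde U,\omega_0}$ uniformly, and
\begin{equation}\label{eq:limrel}
1+\nabla\tilde\eta=\tilde\mu/(\tilde U'\tilde U'^+).
\end{equation}
We mark with a tilde the objects built from $\tilde\eta$. By \eqref{eq:chi}, \eqref{eq:Vin} and \eqref{eq:bounded}, for fixed $m,n,j$,
\[
\eps^{-1}c^W(n_m+n,j)\to\widehat{\tilde G_j[T_m]}(n),\qquad \eps^{-1}c^V(n_m+n,j)\to\widehat{A_mB_j}(n).
\]

Suppose that $(n_m+n,j)$ is coprime. By \eqref{eq:Vout} and \eqref{eq:nohigh}, both functions $P_{n_m+n,j}$ equal their first harmonic up to $o(\eps)$. On a first harmonic $2\,\mathrm{Re}(c\,e(\theta))$, the functional $\J$ is a fixed multiple of $\sqrt{|c|}$. So \eqref{eq:compare} gives
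\begin{equation}\label{eq:moduli}
\big|\widehat{\tilde G_j[T_m]}(n)\big|=\lambda\,\big|\widehat{A_mB_j}(n)\big|,\qquad\lambda=\mu/\tilde\mu .
\end{equation}
For $j=1$ this holds for all $n$. Hence $\tilde G_1[T_m]=\lambda\tilde A_m$, where $\tilde A_m$ is a trigonometric polynomial whose coefficients have the same moduli as those of $A_m$.

Next let $2-q_0\le j<0$. On the ray through $(n_m+n,j)$, this pair is the only lattice point whose first coordinate is within $k^{2/3}$ of $k$. By \eqref{eq:B}, \eqref{eq:Vout} and \eqref{eq:Vin}, the function $P^V$ of this ray is $O(\eps/k)$. So \eqref{eq:bernstein} gives $\tilde G_j[T_m]=0$. The same holds for $j=0$, by \eqref{eq:row0}.

Formula \eqref{eq:vander} now shows that $T_m=\lambda\tilde A_m(q_0\theta)\tilde\kappa(\theta)$. Substituting this into \eqref{eq:moduli}, we obtain for every prime $j$
\begin{equation}\label{eq:primes}
\big|\widehat{\tilde A_m\tilde B_j}(n)\big|=\big|\widehat{A_mB_j}(n)\big|\quad\text{for all $n$ outside one residue class mod $j$}.
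\end{equation}

\subsection{Recovering the potential}

We now let $j\to\infty$ through the primes. Put
\[
\varsigma=\frac{\eta'}{q_0^2}-\frac{q_1}{q_0},\qquad \Gamma=\{(q_0\theta,\varsigma(\theta))\mid\theta\in\T\}\subset\T\times\R .
\]
For $\vartheta\in[0,1)$ and $0\le a<q_0$, let $z_{[a]},\kappa_{[a]},\varsigma_{[a]}$ be the values of $z,\kappa,\varsigma$ at $\theta=(\vartheta+a)/q_0$. Then
\[
B_j=\frac1{q_0}\sum_a\kappa_{[a]}z_{[a]}^j,\qquad \frac{dz_{[a]}}{d\vartheta}=2\pi i\,\varsigma_{[a]}z_{[a]} .
\]

Along a subsequence of primes, each function $(z_{[a]}\bar z_{[b]})^j$ converges weakly in $L^2(d\vartheta)$ to some $E_{ab}$. The matrix $(E_{ab})$ is positive semidefinite almost everywhere. By the Riemann--Lebesgue lemma, $E_{ab}=0$ almost everywhere on the set $\{\varsigma_{[a]}\ne\varsigma_{[b]}\}$. Hence
\[
d\sigma(\vartheta,u)=\frac1{q_0^2}\sum_{a,b}\kappa_{[a]}\bar\kappa_{[b]}E_{ab}\;d\vartheta\;\delta_{\varsigma_{[a]}(\vartheta)}(du)
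\]
is a positive measure carried by $\Gamma$. For every trigonometric polynomial $A$ and every $\tau\in\R$,
\[
\sum_n|\widehat{AB_j}(n)|^2e\Big(\frac{n\tau}j\Big)=\int_0^1(AB_j)\Big(\vartheta+\frac\tau j\Big)\overline{(AB_j)(\vartheta)}\,d\vartheta\ \longrightarrow\ \int|A(\vartheta)|^2e(\tau u)\,d\sigma .
\]
By L\'evy's continuity theorem, the measures $\sum_n|\widehat{AB_j}(n)|^2\delta_{n/j}$ converge weakly to the projection of $|A|^2\sigma$ to the $u$-axis. The same construction for $\tilde\eta$, along a further subsequence, gives a positive measure $\tilde\sigma$ carried by $\tilde\Gamma$.

The functions $\varsigma_{[a]}$ are analytic, nonconstant and pairwise distinct. So only the terms with $a=b$ survive in $\sigma$. Since $\kappa$ does not vanish, the support of $\sigma$ is exactly $\Gamma$. Its projection to the $u$-axis has no atoms.

For each $m$ and $j$, the exceptional residue class in \eqref{eq:primes} corresponds to a coset of $\Z$ on the $u$-axis. Along a subsequence of primes, these cosets converge for every $m$. Thus the projections of $|\tilde A_m|^2\tilde\sigma$ and $|A_m|^2\sigma$ agree outside a countable set $Z$, for all $m$. We remove from $\tilde\sigma$ its part over $Z$. Then the projections agree everywhere.

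We have $|\tilde A_0|=1$. For $m\ge1$ we have $|\tilde A_m|^2=2+2\,\mathrm{Re}(\zeta_me(m\vartheta))$ with $|\zeta_m|=1$. Consequently, for every continuous function $\Phi$ and every $m\ge1$,
\begin{equation}\label{eq:moments}
\int\Phi(u)\,d\tilde\sigma=\int\Phi(u)\,d\sigma,\qquad
\int\mathrm{Re}\big(\zeta_me(m\vartheta)\big)\Phi(u)\,d\tilde\sigma=\int\cos(2\pi m\vartheta)\,\Phi(u)\,d\sigma .
\end{equation}

To find the phases $\zeta_m$, let $\Phi\ge0$ concentrate at $u=\max\varsigma$, normalized by $\int\Phi\,d\sigma=1$. The maximum of $\varsigma$ is attained only at $\theta=0$, so the last integral in \eqref{eq:moments} tends to $1$. The projections of $\Phi\tilde\sigma$ to $\T$ are probability measures. Any limit of them is carried by $\{\zeta_me(m\vartheta)=1\}$, for every $m$. The case $m=1$ shows that this limit is a point mass at some $\vartheta_0$. It follows that $\zeta_m=e(-m\vartheta_0)$ for all $m$.

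Translate $\tilde\sigma$ and $\tilde\Gamma$ by $-\vartheta_0$, and let $\iota(\vartheta,u)=(-\vartheta,u)$. Then \eqref{eq:moments} says that
\[
\tilde\sigma+\iota_*\tilde\sigma=\sigma+\iota_*\sigma ,\qquad\text{and therefore}\qquad \Gamma\cup\iota\Gamma\subset\tilde\Gamma\cup\iota\tilde\Gamma .
\]
By Lemma \ref{lem:base}, the set on the left has $2q_0$ points over all but finitely many $\vartheta$. The set on the right has at most $2q_0$ points over each $\vartheta$. So the two sets coincide. This means that, for every $\theta$,
\[
\tilde\eta'(\theta+\vartheta_0/q_0)\in\{\eta'(\pm\theta+i/q_0)\mid 0\le i<q_0\}.
\]
The left side is of class $C^{s-5}$. By the choice of $s$, it cannot pass from one of these functions to another. Hence $\tilde\eta(\theta)=\pm\eta(\pm\theta+\theta_0)+\mathrm{const}$ for some $\theta_0$, with equal signs.

Put $\check U(\theta)=\pm U_0(\pm\theta+\theta_0)$. By \eqref{eq:limrel} and Lemma \ref{lem:aa}(1), the products $\tilde U'\tilde U'^+$ and $\check U'\check U'^+$ are proportional. Since $q_0$ is odd, the operator $f\mapsto f+f^+$ is injective. So $\log\tilde U'-\log\check U'$ is constant, and therefore so is $\tilde U-\check U$. It follows that
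\[
V_{\tilde U,\omega_0}(x)=V_0(\pm x+c)
\]
for some $c$. Thus $d(V_k,W_k)\to0$ along our subsequence, which contradicts \eqref{eq:far}. This proves Theorem \ref{thm:main}.\qed

\section{Proof of Corollary \ref{cor:beta} and Theorem \ref{thm:flex}}\label{sec:rest}

Let $V\in\mathcal R\cap\mathcal U$ and $\beta_W=\beta_V$. Then $\ell_W=\ell_V$, so $W(x)=V(\pm x+c)+c'$ by Theorem \ref{thm:main}. Hence $\beta_W=\beta_V+c'$, and so $c'=0$. The reverse inclusion holds because translating a configuration, or reflecting it and reversing its order, preserves the rotation number and carries the action of $V$ to that of $V(\pm x+c)$. This proves Corollary \ref{cor:beta}.

For Theorem \ref{thm:flex}, let $(x_i)$ be a minimal configuration of $V$ with rotation number $\omega$. Varying a single particle gives $2+V''(x_i)\ge0$, so $\varphi(x_i)=0$ for all $i$. The configuration therefore has the same mean action for $V+\varphi$ as for $V$, and $\beta_{V+\varphi}(\omega)\le\beta_V(\omega)$. The opposite inequality holds because $\varphi\ge0$.\qed

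\end{document}
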